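\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem*{question*}{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\iA}{\mathcal{A}}
\newcommand{\iE}{\mathcal{E}}
\newcommand{\iG}{\mathcal{G}}
\newcommand{\iR}{\mathcal{R}}
\newcommand{\iZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tres}{\theta_{\mathrm{res}}}

\begin{document}

\title{Resistance and cut times of the planar Brownian trace}
\author{Claude}
\date{Autonomous unpublished manuscript}

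\begin{abstract}
Divide a planar Brownian path into $n$ pieces of equal duration, and join two pieces by an edge if they meet. B\"aumler and Hutchcroft (2026) showed that the expected effective resistance between the first and the last piece is $n^{\tres+o(1)}$ for some exponent $\tres$. Cut times give $\tres\geq 3/8$, and they asked whether equality holds. We prove that $\tres>3/8$. In fact there is an $\alpha>3/8$ such that, almost surely, the resistance is at least $n^{\alpha}$ for all large $n$. The same lower bound holds with high probability for the trace of an $n$-step simple random walk on $\Z^2$. Both results follow from an estimate for the Dirichlet energy on the Wiener sausage.
\end{abstract}

\maketitle

\section{Introduction}

Let $\{B(t): t\geq 0\}$ be a standard planar Brownian motion. The \emph{block graph} $G_n$ has vertex set $\{0,\dots,n-1\}$, and distinct vertices $i,j$ are adjacent if
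\[B[i/n,(i+1)/n]\cap B[j/n,(j+1)/n]\neq \emptyset.\]
Give every edge unit resistance, and let $R_n$ be the effective resistance between $0$ and $n-1$. The following is the planar Brownian case of a general theorem of B\"aumler and Hutchcroft \cite{BH}.

\begin{theorem*}[B\"aumler--Hutchcroft]
There is a constant $3/8\leq \tres<1$ such that $\E R_n=n^{\tres+o(1)}$ as $n\to\infty$.
\end{theorem*}

Here $3/8$ is the Hausdorff dimension of the set of \emph{cut times}, the times $t$ with $B[0,t)\cap B(t,1]=\emptyset$. They split the network into parts connected in series, which gives the lower bound. The simulations in \cite{BH} put the resistance exponent close to the cut time exponent, and the following problem is raised in \cite[Section~1.4]{BH}.

\begin{question*}[B\"aumler--Hutchcroft]
Are the two exponents equal in the plane? That is, do we have $\tres=3/8$?
\end{question*}

Our main result is that they differ.

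\begin{theorem}\label{t:block}
There is an $\alpha>3/8$ such that, almost surely, $R_n\geq n^{\alpha}$ for all large $n$. In particular, $\tres>3/8$.
\end{theorem}

The \emph{trace} of a walk is the graph formed by the vertices it visits and the edges it traverses, taken without multiplicity.

\begin{theorem}\label{t:walk}
There is an $\alpha>3/8$ with the following property. Let $(S_k)$ be a simple random walk on $\Z^2$. With probability tending to one, the effective resistance between $S_0$ and $S_n$ in the trace of $S_0,\dots,S_n$ is at least $n^{\alpha}$.
\end{theorem}

The additional resistance comes from places where all the current has to pass through three parallel strands. The number of such places of diameter about $r$ has order $r^{-3/4}$, as does the number of discs of radius $r$ needed to cover the cut points. However, the strands contain no cut point of the whole path. As a result the contributions of different scales can be added, and $L$ scales improve the cut time bound by a factor of order $L$. Each strand is itself a Brownian path, so the improvement can be iterated.

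The argument gives no useful numerical value for $\alpha$, and it does not determine $\tres$. We do not know the answer even to the following.

\begin{question}
Is $\tres<1/2$?
\end{question}

\section{Related work and general statements}\label{s:rel}

Burdzy \cite{Bu} proved that planar Brownian motion has cut times. Lawler \cite{L1,L2} expressed their dimension, and their number for simple random walk, through an intersection exponent. This exponent was computed by Lawler, Schramm and Werner \cite{LSW}.

The resistance of a random walk trace was considered by Banavar, Harris and Koplik \cite{BHK}, and rigorous exponent inequalities go back to Burdzy and Lawler \cite{BL}. The resistance is bounded below in terms of the number of cut times, and above by the length of the loop erasure. In the plane these have exponents $3/8$ and $5/8$, the latter by Kenyon \cite{Ke}. In dimensions four and higher the resistance and the number of cut times grow like the same power of $n$, see Croydon \cite{Cr} and Shiraishi \cite{S1}. To our knowledge, $3/8$ was the best lower bound for the planar resistance exponent, both for the walk and for the block graph.

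We deduce Theorems~\ref{t:block} and \ref{t:walk} from a statement that involves no discretization. For a compact set $K$ in the plane let $K^{\eps}$ be its open $\eps$-neighborhood. The \emph{energy} of a locally Lipschitz function $f\colon K^{\eps}\to [0,1]$ is
\[\iE(f)=\int_{K^{\eps}}|\nabla f|^2.\]
It is invariant under similarities of the plane.

\begin{theorem}\label{t:sausage}
There is a $\gamma>3/4$ such that, almost surely, for all small $\eps>0$ there is a locally Lipschitz function $f\colon B[0,1]^{\eps}\to[0,1]$ satisfying
\begin{enumerate}
\item $f=0$ on $\{B(0)\}^{\eps}$ and $f=1$ on $\{B(1)\}^{\eps}$;
\item $\iE(f)\leq \eps^{\gamma}$.
\end{enumerate}
\end{theorem}

In Section~\ref{s:gates} we define gates, which are small discs that cut the path in a tidy way, and we estimate their number. The first moment estimate is a form of Lawler's separation lemma \cite{L1}, and we derive the version we need. For the second moment we use the stopping time argument that turns a bound on a mean into an exponential tail. It appears for local times in Angel, Balka, M\'ath\'e and Peres \cite[Section~6]{ABMP}, and for subadditive functionals of the trace in \cite{BH} and in Shiraishi \cite{S2}. The comparison of two time scales in Lemma~\ref{l:blocks} is taken from \cite{S2}.

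In Section~\ref{s:res} we place parallel strands in the gates and iterate. The underlying picture, singly connected links alternating with multiply connected blobs of all sizes, is familiar from critical percolation, see Coniglio \cite{Co}. The three theorems are proved in Section~\ref{s:proofs}.

\section{Preliminaries}\label{s:pre}

We identify the plane with $\mathbb{C}$. The open and the closed disc with center $z$ and radius $r$ are $U(z,r)$ and $D(z,r)$. We use the same letter for a path and its range, and $\oplus$ denotes concatenation. When a similarity of ratio $r$ is applied to a path, time is multiplied by $r^2$. The law of Brownian motion started at $x$ is $\P_x$. The letters $c,C$ denote positive absolute constants whose values may change, while numbered constants are fixed.

For $s>0$ run two independent Brownian motions from points of the unit circle until they leave $U(0,e^s)$. Let $q(s)$ be the supremum, over the starting points, of the probability that the paths are disjoint. Put $q(s)=1$ for $s\leq 0$. The next theorem combines the estimates of \cite{L1} with the value of the exponent from \cite{LSW}.

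\begin{theorem}[Lawler, Lawler--Schramm--Werner]\label{t:LSW}
For all $s\geq 0$ and $t\geq 1$ we have
\begin{gather}
ce^{-5s/4}\leq q(s)\leq Ce^{-5s/4},\label{eq:space}\\
\P(B[0,t]\cap B[t+1,2t+1]=\emptyset)\leq Ct^{-5/8}.\label{eq:time}
\end{gather}
\end{theorem}

We recall two families of measures on paths, see \cite[Section~5.2]{L3}. Let $W$ be a bounded domain and let $x,y\in W$. Take the law of the Brownian bridge from $x$ to $y$ of duration $t$, multiply it by the heat kernel $p_t(x,y)$, integrate over $t>0$, and restrict the result to paths in $W$. This defines $\mu^W_{x,y}$. Its total mass is the Green function $G_W(x,y)$, which has a positive lower bound on compact subsets of $W\times W$. The Markov property takes the following form. For a stopping time $T$, the restriction of $\mu^W_{x,y}$ to paths of duration greater than $T$ is obtained by running Brownian motion from $x$ until $T$, killing it if it leaves $W$, and continuing according to $\mu^W_{B(T),y}$.

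Now let $\Gamma,\Gamma'$ be the boundary circles of an annulus. Start Brownian motion uniformly on the circle in the annulus whose logarithmic radius differs from that of $\Gamma$ by $h$, and stop it on $\Gamma\cup\Gamma'$. Restrict its law to paths that end on $\Gamma'$ and divide by $h$. The limit as $h\to0$ is the \emph{excursion measure} $\nu_{\Gamma,\Gamma'}$. Time reversal maps it to $\nu_{\Gamma',\Gamma}$. Up to a time change, so does the inversion that exchanges the two circles.

We use the following standard decompositions of a Brownian motion started at $x\in W$ and stopped on $\partial W$.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} Suppose that $W$ contains the open annulus and $\Gamma$, that $\Gamma'\subset \partial W$, and that every path from $x$ to $\Gamma'$ meets $\Gamma$. On the event that the path ends on $\Gamma'$, write it as $\beta\oplus \xi$ by cutting at its last visit to $\Gamma$. The joint law of the two parts is
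$\pi\,\mu^W_{x,\xi(0)}(\mathrm{d}\beta)\,\nu_{\Gamma,\Gamma'}(\mathrm{d}\xi)$.
\item\label{P2} Let $D\subset W\setminus\{x\}$ be a closed disc. Condition on the path hitting $D$, on its part up to the first visit $u\in\partial D$, and on its part from the last visit $v\in \partial D$ onwards. Then the remaining part has law $\mu^W_{u,v}/G_W(u,v)$.
\end{enumerate}

\section{Counting gates}\label{s:gates}

Let $Q=(-3,3)\times(-1,1)$ and $\Delta=D(-2,1/2)$. A \emph{crossing} is a path that starts in $\Delta$, ends when it first leaves $Q$, and does so on the side $\{\re w=3\}$. In this section and the next, probabilities refer to Brownian motion started at some $x\in \Delta$ and stopped at its exit time $\tau$ from $Q$. All estimates are uniform in $x$.

For $0<r\leq 10^{-3}$ let $\iZ_r=10r\Z^2\cap D(0,1/4)$. This set has at least $cr^{-2}$ elements.

\begin{definition}\label{d:gate}
Let $z\in\iZ_r$ and let $\omega$ be a crossing that hits $D(z,r)$. Cutting at its first and last visits to this disc, write $\omega=\omega^-\oplus\omega^0\oplus\omega^+$. We call $z$ a \emph{gate of radius $r$} if
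\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} $\omega^-\cap\omega^+=\emptyset$, $\omega^-\subset\{\re w<3/4\}$ and $\omega^+\subset\{\re w>-3/4\}$;
\item\label{G2} $\omega^{\pm}\cap D(z,2r)\subset\{\pm\re(w-z)>r/2\}$;
\item\label{G3} $\omega^0\subset U(z,3r/2)$;
\item\label{G4} between its first and last visits to $D(z,2r)$, the path $\omega$ stays in $D(z,4r)$.
\end{enumerate}
The \emph{local coordinate} at the gate is $(w-z)/r$. Let $N_r$ be the number of gates of radius $r$, with $N_r=0$ if the path is not a crossing.
\end{definition}

This section is devoted to the following estimate.

\begin{proposition}\label{p:moments}
For all $0<r\leq 10^{-3}$ and $x\in\Delta$ we have
\[\E_x N_r\geq cr^{-3/4}\quad\text{and}\quad \E_x N_r^2\leq Cr^{-3/2}.\]
\end{proposition}

We start by showing that the middle part of a gate can be resampled. Put $V=U(0,3/2)$.

\begin{lemma}\label{l:resample}
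Let $z\in\iZ_r$.
\begin{enumerate}
\item\label{i:law} Condition on $z$ being a gate and on $\omega^{\pm}$. In the local coordinate $\omega^0$ has law $\mu^V_{u,v}/G_V(u,v)$, where $|u|=|v|=1$, $\re u<-1/2$ and $\re v>1/2$. In particular $G_V(u,v)\leq C$.
\item\label{i:other} Suppose that $z$ is a gate, and replace $\omega^0$ by any path in $U(z,3r/2)$ with the same endpoints. This changes neither the set of gates of radius $r$ nor the middle parts of the other gates of radius $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Once \ref{G3} holds, the other conditions depend only on $\omega^{\pm}$. Hence \eqref{i:law} follows from \ref{P2}, and $z$ is still a gate after the replacement in \eqref{i:other}.

Let $z'\neq z$ be another gate of radius $r$. The discs $D(z,4r)$ and $D(z',4r)$ are disjoint. By \ref{G4}, either all visits to $D(z,2r)$ precede all visits to $D(z',2r)$, or all of them come later. So only one of the two outer parts for $z'$ meets $D(z,2r)$, and the replacement alters only that part. As $D(z,2r)\subset D(0,1/2)$, conditions \ref{G1}--\ref{G4} for $z'$ are preserved. The replacement can be undone by one of the same kind, so it creates no new gate either.
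\end{proof}

\subsection{The first moment}

Two excursions across an annulus are \emph{$\delta$-separated} if they are disjoint, and whenever one of them has an endpoint on the boundary circle of radius $t$, this endpoint is at distance more than $3\delta t$ from the other excursion. Let $\nu_s$ be the excursion measure from $\{|w|=1\}$ to $\{|w|=e^s\}$.

\begin{lemma}\label{l:sep}
There is a $0<\delta<1/10$ such that for all $s\geq3$ the $\delta$-separated pairs have $\nu_s\otimes\nu_s$-measure at least $ce^{-5s/4}$.
\end{lemma}

\begin{proof}
We first prove that
\begin{equation}\label{eq:disj}
(\nu_s\otimes\nu_s)(\xi^1\cap \xi^2=\emptyset)\geq ce^{-5s/4}.
\end{equation}
Write $T_t$ for the time at which a path first hits $\{|w|=e^t\}$. Let $B^1,B^2$ be independent Brownian motions, and let $E$ be the event that they are disjoint up to their times $T_{s+1}$. Choose starting points on the unit circle with $\P(E)\geq q(s+1)/2$.

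Let $M\geq1$, and suppose that $E$ holds and $B^1$ has $T_{-M}<T_{s+1}$. Then $T_k<T_{-M}<T_{k+1}$ for an integer $0\leq k<s+1$, and three things happen in succession. First, the paths are disjoint up to their times $T_k$, which has probability at most $q(k)$. Second, $B^1$ goes from radius $e^k$ to radius $e^{-M}$ before reaching radius $e^{k+1}$. Meanwhile it makes no loop around $0$ in $\{1<|w|<e^k\}$, since such a loop would meet $B^2$. Each of the $k$ annuli $\{e^{j-1}<|w|<e^j\}$ offers a fixed chance of a loop, so this step has conditional probability at most $\min\{1/M,e^{-ck}\}$. Third, the paths are disjoint between their times $T_{k+1}$ and $T_{s+1}$, which has conditional probability at most $q(s-k)$. By \eqref{eq:space} the total is at most
\[Cq(s+1)\sum_{k\geq0}\min\{1/M,e^{-ck}\}.\]
Fix $M$ so that this is at most $q(s+1)/8$. The same bound applies to $B^2$. Thus with probability at least $q(s+1)/4$ the event $E$ holds and both paths stay in $W=\{e^{-M}<|w|<e^{s+1}\}$ until $T_{s+1}$. Apply \ref{P1} to each of them with $\Gamma=\{|w|=e\}$. For $|x|=1$ and $|y|=e$ the Green function $G_W(x,y)$ is bounded uniformly in $s$, so \eqref{eq:disj} follows by scaling.

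Next we bound the measure of the disjoint pairs for which $\xi^2$ comes within $3\delta e^s$ of the outer endpoint of $\xi^1$. Under $\nu_s$, the law of the path from $T_1$ onwards is dominated by the law of a Brownian motion started uniformly on $\{|w|=e\}$ and stopped at $T_s$. Disjointness between $T_1$ and $T_{s-1}$ therefore contributes at most $q(s-2)$. After $T_{s-1}$ the second path has to hit a given disc of radius $3\delta e^s$, centered on the outer circle, before leaving $U(0,e^s)$. This has probability at most $C/\log(1/\delta)$. So these pairs have measure at most $Ce^{-5s/4}/\log(1/\delta)$.

Exchanging the excursions, and using inversion together with time reversal, we get the same bound for the other three endpoints. For small $\delta$ the sum of the four bounds is at most half of the right side of \eqref{eq:disj}.
\end{proof}

\begin{lemma}\label{l:first}
Each $z\in\iZ_r$ is a gate with probability at least $cr^{5/4}$.
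\end{lemma}

\begin{proof}
Let $\Gamma=\partial D(z,1/4)$ and $\Gamma'=\partial D(z,3r)$. Consider paths that hit $\Gamma'$, and write them as
\[\beta^-\oplus \xi^-\oplus\beta^0\oplus \xi^+\oplus\beta^+,\]
where $\xi^-$ is the first excursion from $\Gamma$ to $\Gamma'$ and $\xi^+$ is the first excursion back. Let $y^{\pm}\in\Gamma$ and $w^{\pm}\in\Gamma'$ be the endpoints of $\xi^{\pm}$. By \ref{P1} and the strong Markov property, the joint law of the five parts is
\begin{equation}\label{eq:five}
\pi^2\,\mu^{Q\setminus D(z,3r)}_{x,y^-}(\mathrm{d}\beta^-)\,\nu_{\Gamma,\Gamma'}(\mathrm{d}\xi^-)\,
\mu^{U(z,1/4)}_{w^-,w^+}(\mathrm{d}\beta^0)\,\nu_{\Gamma',\Gamma}(\mathrm{d}\xi^+)\,\P_{y^+}(\mathrm{d}\beta^+).
\end{equation}
By Lemma~\ref{l:sep} and time reversal, the $\delta$-separated pairs $(\xi^-,\xi^+)$ have measure at least $cr^{5/4}$. Fix such a pair. We will find sets of measure at least $c$ for each of $\beta^-,\beta^0,\beta^+$ on which $z$ is a gate.

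Two distinct points on one boundary circle of an annulus can be joined by disjoint arcs to any two distinct points on the other. Thickening such arcs, we find disjoint domains $O^{\pm}\subset Q$ with
\begin{gather*}
\Delta\cup\{y^-\}\subset O^-\subset\{\re w<3/4\},\\
\{w\in Q:\re w>2\}\cup\{y^+\}\subset O^+\subset\{\re w>-3/4\},\\
\overline{O^{\pm}}\cap D(z,1/4)\subset U(y^{\pm},\delta/4).
\end{gather*}
In the local coordinate we similarly find disjoint domains $I^{\pm}$ such that $I^{\pm}\setminus D(0,1)$ are connected and
\begin{gather*}
w^{\pm}\in I^{\pm},\qquad \overline{I^{\pm}}\subset U(0,3)\cup U(w^{\pm},3\delta),\\
I^{\pm}\cap D(0,2)=\{w\in D(0,2):\pm\re w>1/2\}.
\end{gather*}
The same domains serve for all nearby values of $(z,y^{\pm})$, respectively of the local coordinates of $w^{\pm}$. By separation these parameters range over compact sets on which $y^-\neq y^+$ and $w^-\neq w^+$. So finitely many choices of domains suffice, with the marked points lying in fixed compact subsets of them.

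We require that $\beta^-\subset O^-$, and that $\beta^+$ stays in $O^+$ until it reaches $\{\re w=3\}$. In the local coordinate we require that $\beta^0$ successively
\begin{itemize}
\item stays in $I^-$ until it hits $D(0,1)$;
\item stays in $V$ until it hits $D(3/4,1/8)$;
\item stays in $I^+$ until it leaves $U(0,5/4)$, and does so in $\{\re w>1\}$;
\item stays in $I^+\setminus D(0,1)$ until it ends.
\end{itemize}
By the Markov property and the lower bound for Green functions on compact sets, each of the three sets of paths has measure at least $c$.

For these paths $\omega^{\pm}\subset \beta^{\pm}\cup \xi^{\pm}\cup I^{\pm}$. The two unions are disjoint, because $O^{\pm}$ and $I^{\pm}$ meet the closed annulus only in small discs about the endpoints of $\xi^{\pm}$, which $\xi^{\mp}$ avoids. This gives \ref{G1} and \ref{G2}. The part $\omega^0$ is traced during the second and third stages of $\beta^0$, which gives \ref{G3}. Only $\beta^0$ visits $D(z,2r)$, and it stays in $D(z,4r)$, which gives \ref{G4}. The lemma follows from \eqref{eq:five}.
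\end{proof}

\subsection{The second moment}

In the next lemma Brownian motion is not stopped. For integers $0\leq a\leq b$ let
\[X[a,b]=3+\#\{i\in\Z: a\leq i\leq b-3,~B[a,i]\cap B[i+3,b]=\emptyset\},\]
and let $Y_n=\max_{0\leq b\leq n}X[0,b]$. Note that $X[a,b]\leq X[a,m]+X[m,b]$ for $a\leq m\leq b$, and that $X[a,a]=X[a,a+1]=3$.

\begin{lemma}\label{l:blocks}
For all $n\geq1$ we have $\E Y_n^4\leq Cn^{3/2}$.
\end{lemma}

\begin{proof}
Let $y_n=\E Y_n\geq3$. Define stopping times by $t_0=0$ and
\[t_{j+1}=\inf\{b>t_j: X[t_j,b]\geq 2y_n\}.\]
Given the path up to $t_j\leq n$, Markov's inequality shows that $t_{j+1}\leq n$ with probability at most $1/2$. Moreover $X[t_j,b]\leq 2y_n+3\leq 3y_n$ for $t_j\leq b\leq t_{j+1}$. Subadditivity now gives
\begin{equation}\label{eq:tail}
\P(Y_n>3\ell y_n)\leq\P(t_\ell\leq n)\leq 2^{-\ell}\quad\text{for all integers }\ell\geq1.
\end{equation}
It remains to show that $y_n\leq Cn^{3/8}$.

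Summing \eqref{eq:time} over $i$ yields $\E X[0,n]\leq Cn^{3/8}$. For $k\geq2$, subadditivity bounds $Y_{kn}$ by $\max_{j<k}X[0,jn]$ plus the maximum of $k$ copies of $Y_n$. By \eqref{eq:tail} the latter maximum has mean at most $Cy_n\log k$. Therefore
\[y_{kn}\leq Ck^2n^{3/8}+Cy_n\log k.\]
Fix $k$ with $C\log k\leq k^{3/8}/2$. Then $y_{k^j}k^{-3j/8}$ is bounded in $j$, and $y_n$ is non-decreasing.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:moments}]
The first inequality follows by summing Lemma~\ref{l:first} over $\iZ_r$.

Call a gate \emph{timed} if its middle part has duration in $[r^2,2r^2]$, and let $\widetilde N_r$ count the timed gates. By Lemma~\ref{l:resample}~\eqref{i:law}, a gate is timed with conditional probability at least $c$ given its outer parts. By Lemma~\ref{l:resample}~\eqref{i:other}, these outer parts determine which other points of $\iZ_r$ are gates and which are timed gates. Hence for $z\neq z'$ we have
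\[\P_x(z,z'\text{ are timed})\geq c\,\P_x(z\text{ is a gate},~z'\text{ is timed})\geq c^2\,\P_x(z,z'\text{ are gates}).\]
Including the diagonal terms, we obtain $\E_xN_r^2\leq C\E_x\widetilde N_r^2$.

Rescale the path so that $r^2$ becomes the unit of time, and define $X$ and $Y_n$ for the rescaled path. If the middle part of a timed gate starts in the time interval $[i,i+1)$, then the path before $i$ is disjoint from the path between $i+3$ and $\tau/r^2$. Distinct timed gates have distinct values of $i$. Thus $\widetilde N_r\leq X[0,\lfloor\tau/r^2\rfloor]$. Since $\tau$ has an exponential tail, the Cauchy--Schwarz inequality and Lemma~\ref{l:blocks} give
\[\E_x\widetilde N_r^2\leq\sum_{k\geq1}\P_x(\tau\geq k-1)^{1/2}\big(\E Y^4_{\lceil k/r^2\rceil}\big)^{1/2}\leq Cr^{-3/2}.\qedhere\]
\end{proof}

\section{The resistance of a crossing}\label{s:res}

\begin{definition}
Let $\omega$ be a crossing and let $0<\eps<1/4$. A locally Lipschitz function $f\colon\omega^{\eps}\to[0,1]$ is \emph{admissible} if $f(w)=0$ when $\re w\leq-1$ and $f(w)=1$ when $\re w\geq1$. Let
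\[\iR_\eps(\omega)=\big(\inf\{\iE(f): f\text{ is admissible}\}\big)^{-1}.\]
For a Borel set $\iA$ of crossings let $p(\iA)=\inf_{x\in\Delta}\P_x(\iA)$.
\end{definition}

Truncating the function $(1+\re w)/2$ shows that
\begin{equation}\label{eq:trivial}
\iR_\eps(\omega)\geq1/2.
\end{equation}
We will use sets of crossings defined by the condition that $\iR_\eps(\omega)\geq a\eps^{-\gamma}$ for all $\eps$ in an open interval. These sets are closed in the space of crossings, and hence Borel. Indeed, if $\omega_n\to\omega$ and $\eps<\eps'$, then eventually $\omega^\eps\subset\omega_n^{\eps'}$, so $\iR_\eps(\omega)\geq\iR_{\eps'}(\omega_n)$.

Here we prove the following version of Theorem~\ref{t:sausage}.

\begin{proposition}\label{p:crossing}
There are $\gamma>3/4$ and $a>0$ such that the set $\iA$ of crossings with $\iR_\eps(\omega)\geq a\eps^{-\gamma}$ for all $0<\eps<1/4$ satisfies $p(\iA)>0$.
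\end{proposition}

\subsection{Simple and triple gates}

In the local coordinate of a gate, let
\[V^{\pm}=\{w\in V:\pm\re w>1/8\}\]
and
\[\varphi_1(w)=\frac{w+4i}{10},\qquad\varphi_2(w)=-\frac{w}{10},\qquad\varphi_3(w)=\frac{w-4i}{10}.\]
The rectangles $\varphi_j(Q)$ lie in $U(0,3/5)$, at distance at least $1/5$ from each other. The maps $\varphi_1$ and $\varphi_3$ take a crossing to a path from $V^-$ to $V^+$, and $\varphi_2$ takes it to a path from $V^+$ to $V^-$. The \emph{core} of the gate is the rectangle $[-1/10,1/10]\times[-3/5,3/5]$.

\begin{definition}
Let $\iA$ be a Borel set of crossings. A gate is \emph{$\iA$-simple} if, in the local coordinate,
\[\omega^0=\beta_1\oplus\varphi_1(\omega_1)\oplus\beta_2.\]
It is \emph{$\iA$-triple} if
\[\omega^0=\beta_1\oplus\varphi_1(\omega_1)\oplus\beta_2\oplus\varphi_2(\omega_2)\oplus\beta_3\oplus\varphi_3(\omega_3)\oplus\beta_4\]
and
\begin{equation}\label{eq:loops}
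\beta_1\cap\beta_3\neq\emptyset,\qquad\beta_2\cap\beta_4\neq\emptyset.
\end{equation}
In both cases we require that $\omega_j\in\iA$, that $\beta_j\subset V^-$ for odd $j$ and $\beta_j\subset V^+$ for even $j$, and that each $\beta_j$ except the last ends at its first visit to $\varphi_j(\Delta)$. The paths $\varphi_j(\omega_j)$ are the \emph{strands} of the gate.
\end{definition}

\begin{lemma}\label{l:insert}
There is an absolute constant $c_1>0$ with the following property. Given that $z$ is a gate, and given $\omega^{\pm}$, the gate is $\iA$-simple with probability at least $c_1p(\iA)$, and it is $\iA$-triple with probability at least $c_1p(\iA)^3$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:resample}~\eqref{i:law} it suffices to bound the $\mu^V_{u,v}$-measures of these events from below. We treat triple gates; for simple gates one omits the extra stages. Let $A_j=\varphi_j(\{1/2<|w+2|<2/3\})$. Then $\overline{A_1}\subset V^-$ and $\overline{A_2}\subset V^+$, and $\beta_j$ necessarily crosses $A_j$ for $j=1,2$. So \eqref{eq:loops} holds if $\beta_3$ makes a loop around $A_1$ and $\beta_4$ makes a loop around $A_2$, in each case inside the annulus.

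Apply the Markov property at the ends of the first six pieces, and at the time when $\beta_4$ completes its loop. Every strand contributes a factor of at least $p(\iA)$. Every other stage starts in a fixed compact subset of $V^-$ or $V^+$ and contributes at least $c$. The last part of $\beta_4$ contributes $G_{V^+}(y,v)\geq c$, where $y\in\overline{A_2}$.
\end{proof}

The next lemma is the reason for condition \eqref{eq:loops}. Put $\lambda=10^{-3}$.

\begin{lemma}\label{l:cores}
Distinct $\iA$-triple gates of a crossing, with radii in $\{\lambda,\lambda^2,\dots\}$, have disjoint cores.
\end{lemma}

\begin{proof}
For equal radii this follows from the spacing of $\iZ_r$. Let the gates $z,z'$ have radii $r$ and $r'\leq\lambda r$, and suppose that $D(z',r')$ meets the core of $z$. In the local coordinate of $z$, the disc $D(z',2r')$ then lies in $U(0,1)\cap\{|\re w|<1/8\}$. The crossing visits this set only during the three strands of $z$. By \ref{G3}, the whole middle part of $z'$ is traced during one strand.

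If this is the first or the second strand, then $\beta_1$ comes before the middle part of $z'$ and $\beta_3$ comes after it. If it is the third strand, the same is true of $\beta_2$ and $\beta_4$. In both cases \eqref{eq:loops} contradicts \ref{G1} for $z'$.
\end{proof}

The \emph{gap} of a gate is the positive number $\dist(\omega^-,\omega^+)$. We now apply the series and parallel laws.

\begin{lemma}\label{l:series}
Let $\iG$ consist either of one $\iA$-simple gate of a crossing $\omega$, or of finitely many $\iA$-triple gates of $\omega$ with radii in $\{\lambda,\lambda^2,\dots\}$. Assume that every $g\in\iG$ has radius $r_g\geq100\eps$ and gap at least $2\eps$, and that $\iR_{10\eps/r_g}\geq b_g>0$ on $\iA$. Then
\[\iR_\eps(\omega)\geq\frac13\sum_{g\in\iG}b_g.\]
\end{lemma}

\begin{proof}
Let $\kappa>1$. Fix $g\in\iG$ and use its local coordinate, in which the neighborhoods have width $\eps/r_g\leq1/100$. For each strand choose a function $f_j$ that is admissible for $\omega_j$ at width $10\eps/r_g$ and has energy at most $\kappa/b_g$.

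Let $K^{\pm}$ be the union of $\omega^{\pm}$ and the pieces $\beta_j$ that lie in $V^{\pm}$. Define $f_g$ to be $0$ on the neighborhood of $K^-$ and $1$ on the neighborhood of $K^+$. On the neighborhood of the $j$th strand let it equal $f_j\circ\varphi_j^{-1}$ if $j=1,3$, and $1-f_2\circ\varphi_2^{-1}$ if $j=2$.

We check that this is consistent. The neighborhoods of $K^-$ and $K^+$ are disjoint, by the assumption on the gap and since $\dist(V^-,V^+)=1/4$ and $\dist(\omega^{\pm},V^{\mp})\geq1/2$ by \ref{G2}. The neighborhoods of the strands are disjoint from each other and from those of $\omega^{\pm}$. They meet the neighborhood of $V^{\pm}$ only in $\{\pm\re w>1/10\}$, where the two definitions agree.

Thus $f_g$ is locally Lipschitz on $\omega^\eps$, and it is admissible by \ref{G1}. Its gradient vanishes outside the core of $g$, and $\iE(f_g)\leq3\kappa/b_g$. Let $b=\sum_gb_g$ and $f=\sum_g(b_g/b)f_g$. Then $f$ is admissible, and Lemma~\ref{l:cores} gives
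\[\iE(f)=\sum_{g\in\iG}(b_g/b)^2\iE(f_g)\leq3\kappa/b.\]
Now let $\kappa\to1$.
\end{proof}

\subsection{The iteration}

By Proposition~\ref{p:moments} and the Paley--Zygmund inequality, there are $c_2,p_0>0$ such that
\begin{equation}\label{eq:PZ}
\P_x(N_r\geq c_2r^{-3/4})\geq3p_0\quad\text{for all }r\leq\lambda\text{ and }x\in\Delta.
\end{equation}
Each round of the iteration has two steps. The first gains an arbitrarily large factor in resistance, but may lower the probability of success from $p_0$ to a constant $p_1$. The second restores the probability at a fixed cost in resistance.

\begin{lemma}\label{l:gain}
There are $c_3,p_1>0$ such that the following holds for every integer $L\geq1$ and every $\iA$ with $p(\iA)\geq p_0$. Let $Z$ be the sum of $r_g^{3/4}$ over all $\iA$-triple gates $g$ with radius $r_g\in\{\lambda,\dots,\lambda^L\}$. Then $\P_x(Z\geq c_3L)\geq2p_1$ for all $x\in\Delta$.
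\end{lemma}

\begin{proof}
Lemma~\ref{l:insert} and Proposition~\ref{p:moments} give $\E_xZ\geq cc_1p_0^3L$. On the other hand $Z\leq\sum_{j=1}^L\lambda^{3j/4}N_{\lambda^j}$, so Minkowski's inequality and Proposition~\ref{p:moments} give $\E_xZ^2\leq CL^2$. The claim follows from the Paley--Zygmund inequality.
\end{proof}

\begin{lemma}\label{l:boost}
There is an $r_*\leq\lambda$ such that for all $x\in\Delta$ and every $\iA$ with $p(\iA)\geq p_1$ we have
\[\P_x(\text{there is an $\iA$-simple gate of radius }r_*)\geq2p_0.\]
\end{lemma}

\begin{proof}
Choose $r_*$ so small that $m=c_2r_*^{-3/4}$ satisfies $c_1p_1m\geq1/p_0$. We consider only gates of radius $r_*$. Let $F$ be the event that there are at least $m$ gates and none is $\iA$-simple. For $z\in\iZ_{r_*}$ let $E_z$ be the event that $z$ is a gate, there are at least $m$ gates, and no gate other than $z$ is $\iA$-simple.

If $z$ is a gate, then by Lemma~\ref{l:resample}~\eqref{i:other} its outer parts determine whether $E_z$ holds. The events $E_z\cap\{z\text{ is $\iA$-simple}\}$ are pairwise disjoint, so Lemma~\ref{l:insert} yields
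\[1\geq\sum_z\P_x(E_z,~z\text{ is $\iA$-simple})\geq c_1p_1\sum_z\P_x(E_z)\geq c_1p_1m\,\P_x(F).\]
Hence $\P_x(F)\leq p_0$, and we conclude by \eqref{eq:PZ}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:crossing}]
The constants $c_3$ and $r_*$ do not depend on $L$. So we can fix $L$ with $c_3L(r_*/100)^{3/4}\geq18$, and then by continuity fix $\gamma>3/4$ with
\begin{equation}\label{eq:gamma}
\frac{c_3L}{9}\left(\frac{r_*}{100}\right)^{\gamma}\lambda^{L(\gamma-3/4)}\geq1.
\end{equation}

For $0<\zeta<1/4$ let $H_\zeta$ be the event that some gate with radius in $\{\lambda,\dots,\lambda^L,r_*\}$ has gap less than $\zeta$. There are finitely many possible gates, so $\P_x(H_\zeta)\to0$ as $\zeta\to0$. By \ref{G1}, the event $H_\zeta$ does not depend on the path before it first leaves $U(-2,3/4)$. Hence $\P_x(H_\zeta)$ is harmonic in this disc, and by Harnack's inequality the convergence is uniform on $\Delta$. Fix $\zeta$ such that $\P_x(H_\zeta)\leq\min\{p_0,p_1\}$ on $\Delta$, and set
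\[\eps_0=\min\{\zeta/2,\lambda^L/100\},\qquad\eps_1=r_*\eps_0/10,\qquad a=\eps_1^{\gamma}/2.\]

For $0\leq\eta\leq\eps_1$ let $\iA(\eta)$ be the set of crossings with $\iR_\eps\geq a\eps^{-\gamma}$ for all $\eta<\eps<1/4$. By \eqref{eq:trivial}, this inequality holds for every crossing when $\eps\geq\eps_1$. In particular $p(\iA(\eps_1))\geq p_0$ by \eqref{eq:PZ}. We claim that for $0<\eta\leq\eps_1$
\begin{equation}\label{eq:step}
p(\iA(\eta))\geq p_0\quad\Longrightarrow\quad p(\iA(r_*\eta/10))\geq p_0.
\end{equation}

Apply Lemma~\ref{l:gain} to $\iA(\eta)$. With probability at least $p_1$ we have $Z\geq c_3L$ and $H_\zeta$ fails. If $\eta<\eps<\eps_0$, then $\eta<10\eps/r_g<1/4$ for every gate $g$ counted in $Z$. So on this event Lemma~\ref{l:series} gives
\[\iR_\eps\geq\frac13\sum_ga\left(\frac{r_g}{10\eps}\right)^{\gamma}\geq a'\eps^{-\gamma},\quad\text{where}\quad a'=\frac{ac_3L}{3\cdot10^{\gamma}}\,\lambda^{L(\gamma-3/4)}.\]
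Thus the set $\iA'$ of crossings with $\iR_\eps\geq a'\eps^{-\gamma}$ for all $\eta<\eps<\eps_0$ satisfies $p(\iA')\geq p_1$.

Now apply Lemma~\ref{l:boost} to $\iA'$. With probability at least $p_0$ there is an $\iA'$-simple gate of radius $r_*$ and $H_\zeta$ fails. If $r_*\eta/10<\eps<\eps_1$, then $\eta<10\eps/r_*<\eps_0$. So on this event Lemma~\ref{l:series} and \eqref{eq:gamma} give
\[\iR_\eps\geq\frac{a'}{3}\left(\frac{r_*}{10\eps}\right)^{\gamma}\geq a\eps^{-\gamma}.\]
This proves \eqref{eq:step}. The sets $\iA(\eta)$ decrease to $\iA(0)$ as $\eta\to0$, so iterating \eqref{eq:step} yields $p(\iA(0))\geq p_0$.
\end{proof}

\section{Proofs of the main theorems}\label{s:proofs}

\subsection{The Wiener sausage}

It is enough to find one crossing from Proposition~\ref{p:crossing} that the rest of the path does not bypass. As in the usual proof that cut times exist almost surely, we look near time zero.

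\begin{proof}[Proof of Theorem~\ref{t:sausage}]
Let $\gamma,a,\iA$ be as in Proposition~\ref{p:crossing}, and let $B(0)=0$. Put $\rho_k=100^{-k}$ and $\psi_k(w)=\rho_k(w+5)$, and let $\sigma_k$ be the hitting time of $\{|w|=\rho_k\}$. For $k\geq2$ let $E_k$ be the event that after $\sigma_k$ the path successively
\begin{enumerate}[label=(\roman*)]
\item\label{s1} stays in $U(0,10\rho_k)\cap\{\re w<15\rho_k/4\}$ until it hits $\psi_k(\Delta)$;
\item\label{s2} traces $\psi_k(\omega)$ for some $\omega\in\iA$;
\item\label{s3} stays in $\{\re w>7\rho_k\}$ until $\sigma_{k-1}$;
\item\label{s4} avoids $D(0,20\rho_k)$ until $\sigma_0$.
\end{enumerate}
The first three stages have probability at least $c$ in total. For $0\leq j<k$, given the path up to $\sigma_{k-1}$, it avoids $D(0,20\rho_k)$ during $[\sigma_{k-1},\sigma_j]$ with probability
\[\frac{\log5}{\log5+(k-1-j)\log100}.\]
Consequently
\[\P(E_k)\geq\frac ck\quad\text{and}\quad\P(E_k\cap E_l)\leq\frac{C}{l(k-l)}\quad\text{for }2\leq l<k.\]
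So the number of $k\leq n$ for which $E_k$ holds has mean at least $c\log n$ and second moment at most $C\log^2n$. By the Paley--Zygmund inequality, infinitely many $E_k$ hold with positive probability.

Almost surely $B$ never returns to $0$. Hence for each $j$, replacing $\sigma_0$ by $\sigma_j$ in \ref{s4} almost surely affects only finitely many $k$. Since $\sigma_j\to0$, Blumenthal's zero-one law shows that infinitely many $E_k$ hold almost surely. Using again that $B$ does not return to $0$, we can choose $k$ such that $E_k$ holds, $\sigma_{k-1}<1$, and $B[\sigma_{k-1},1]$ avoids $D(0,20\rho_k)$.

Let $K^-$ and $K^+$ be the parts of $B[0,1]$ before and after stage \ref{s2}. Then
\[K^-\subset D(0,10\rho_k)\cap\{\re w<15\rho_k/4\},\qquad K^+\subset\{\re w>7\rho_k\}\cup\{|w|>20\rho_k\}.\]
Let $\eps<\rho_k/4$, and choose $f_0$ admissible for $\omega$ at width $\eps/\rho_k$ with $\iE(f_0)\leq2a^{-1}(\eps/\rho_k)^{\gamma}$. Define $f$ to be $0$, $f_0\circ\psi_k^{-1}$ and $1$ on the $\eps$-neighborhoods of $K^-$, $\psi_k(\omega)$ and $K^+$, respectively. The inclusions above show that this is consistent, and $\iE(f)=\iE(f_0)$. The theorem follows with any exponent in $(3/4,\gamma)$.
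\end{proof}

\subsection{The block graph and the random walk}

The following deterministic lemma transfers energy bounds to graphs.

\begin{lemma}\label{l:graph}
Let $K$ be compact, let $z_0,z_1\in K$, and let $f\colon K^{\eps}\to[0,1]$ be locally Lipschitz with $f=j$ on $U(z_j,\eps)$ for $j=0,1$. Let $G$ be a finite connected graph with vertices $v_0,v_1$, and assign a point $x_v$ of the plane to each vertex $v$. Assume that
\begin{enumerate}
\item $\dist(x_v,K)\leq\eps/4$ for all $v$, and $|x_{v_j}-z_j|\leq\eps/4$ for $j=0,1$;
\item $|x_v-x_{v'}|\leq\eps/4$ whenever $v,v'$ are adjacent;
\item for each disc of radius $\eps/2$, at most $M$ edges have an endpoint $v$ with $x_v$ in the disc.
\end{enumerate}
Then the effective resistance between $v_0$ and $v_1$ is at least $c/(M\iE(f))$.
\end{lemma}

\begin{proof}
Let $F(v)$ be the average of $f$ over $U(x_v,\eps/4)$, so that $F(v_j)=j$. For an edge $\{v,v'\}$ both averaging discs lie in $U(x_v,\eps/2)\subset K^{\eps}$. The Poincar\'e inequality gives
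\[|F(v)-F(v')|^2\leq C\int_{U(x_v,\eps/2)}|\nabla f|^2.\]
Summing over the edges, we see that the Dirichlet energy of $F$ is at most $CM\iE(f)$. The Dirichlet principle finishes the proof.
\end{proof}

In the last two proofs $\gamma$ is the exponent of Theorem~\ref{t:sausage}, and $\alpha$ is any number in $(3/8,\gamma/2)$.

\begin{proof}[Proof of Theorem~\ref{t:block}]
Let $\eps=n^{-1/2}\log n$ and $x_i=B(i/n)$. By L\'evy's modulus of continuity, almost surely, for all large $n$ every piece $B[i/n,(i+1)/n]$ has diameter at most $\eps/8$. Then the first two conditions of Lemma~\ref{l:graph} hold for $G_n$, with $K=B[0,1]$, $z_j=B(j)$, $v_0=0$ and $v_1=n-1$.

From any starting point, the expected number of visits of $x_0,\dots,x_n$ to a given disc of radius $2\eps$ is at most
\[1+\sum_{k=1}^n\frac{2n\eps^2}{k}\leq C\log^3n.\]
As in \eqref{eq:tail}, stop each time the count has grown by twice this bound. We find that there are more than $\log^5n$ visits with probability at most $Ce^{-c\log^2n}$. Apply this to the sequence $(x_j)_{i\leq j<n}$ and the disc $D(x_i,2\eps)$, for each $i<n$. By the Borel--Cantelli lemma, almost surely, for all large $n$ no disc of radius $\eps$ contains more than $\log^5n$ of the points $x_i$. So the third condition holds with $M=\log^{10}n$.

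Theorem~\ref{t:sausage} and Lemma~\ref{l:graph} now give $R_n\geq c\eps^{-\gamma}/\log^{10}n\geq n^{\alpha}$ for all large $n$. It follows that $\E R_n\geq n^{\alpha}/2$ for large $n$, and so $\tres\geq\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:walk}]
Let $S_0=0$. By the Koml\'os--Major--Tusn\'ady approximation, see \cite[Chapter~7]{LL}, for each $n$ we can couple the walk with $B$ so that
\[\max_{k\leq n}\big|\sqrt{2/n}\,S_k-B(k/n)\big|\leq Cn^{-1/2}\log n\]
with probability tending to one. Let $\eps=n^{-1/2}\log^2n$, and put $x_v=\sqrt{2/n}\,v$ for each vertex $v$ of the trace. On the above event, for large $n$, the conditions of Lemma~\ref{l:graph} hold with $v_0=S_0$, $v_1=S_n$ and $M=C\log^4n$. By Theorem~\ref{t:sausage}, with probability tending to one the resistance is at least $c\eps^{-\gamma}/\log^4n\geq n^{\alpha}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABMP} O.~Angel, R.~Balka, A.~M\'ath\'e, Y.~Peres, Restrictions of H\"older continuous functions, \emph{Trans. Amer. Math. Soc.} \textbf{370} (2018), 4223--4247.

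\bibitem{BHK} J.~R.~Banavar, A.~B.~Harris, J.~Koplik, Resistance of random walks, \emph{Phys. Rev. Lett.} \textbf{51} (1983), 1115--1118.

\bibitem{BH} J.~B\"aumler, T.~Hutchcroft, On self-similar random quotients of the line, arXiv:2610.39953 (2026).

\bibitem{Bu} K.~Burdzy, Cut points on Brownian paths, \emph{Ann. Probab.} \textbf{17} (1989), 1012--1036.

\bibitem{BL} K.~Burdzy, G.~F.~Lawler, Rigorous exponent inequalities for random walks, \emph{J. Phys. A} \textbf{23} (1990), L23--L28.

\bibitem{Co} A.~Coniglio, Cluster structure near the percolation threshold, \emph{J. Phys. A} \textbf{15} (1982), 3829--3844.

\bibitem{Cr} D.~A.~Croydon, Random walk on the range of random walk, \emph{J. Stat. Phys.} \textbf{136} (2009), 349--372.

\bibitem{Ke} R.~Kenyon, The asymptotic determinant of the discrete Laplacian, \emph{Acta Math.} \textbf{185} (2000), 239--286.

\bibitem{L1} G.~F.~Lawler, Hausdorff dimension of cut points for Brownian motion, \emph{Electron. J. Probab.} \textbf{1} (1996), no.~2.

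\bibitem{L2} G.~F.~Lawler, Cut times for simple random walk, \emph{Electron. J. Probab.} \textbf{1} (1996), no.~13.

\bibitem{L3} G.~F.~Lawler, \emph{Conformally invariant processes in the plane}, American Mathematical Society, 2005.

\bibitem{LL} G.~F.~Lawler, V.~Limic, \emph{Random walk: a modern introduction}, Cambridge University Press, 2010.

\bibitem{LSW} G.~F.~Lawler, O.~Schramm, W.~Werner, Values of Brownian intersection exponents, II: Plane exponents, \emph{Acta Math.} \textbf{187} (2001), 275--308.

\bibitem{S1} D.~Shiraishi, Exact value of the resistance exponent for four dimensional random walk trace, \emph{Probab. Theory Related Fields} \textbf{153} (2012), 191--232.

\bibitem{S2} D.~Shiraishi, Graph distance and percolation dimension of three-dimensional Brownian motion, arXiv:2610.32137 (2026).

\end{thebibliography}

\end{document}
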